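\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{Trace}}

\begin{document}

\title{Functional Differencing in Sparse Networks:\\ A Sharp Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Worker-firm networks are sparse, and they may contain almost no short cycles. \citet{BD} characterize the moment restrictions that are free of worker and firm effects in a logit model on a network, and leave open when the common parameter can be estimated from them. We answer this question for random networks with $J$ firms, bounded average degree, and sorting. The answer depends on the largest eigenvalue $\rho$ of a matrix that counts movers between firms, weighted by the standard deviations of their outcomes. If $\rho>1$, an explicit estimator based on long loops is $\sqrt J$-consistent and asymptotically normal, the conditional maximum likelihood estimator is $\sqrt J$-consistent, and a confidence set with finite-sample validity shrinks at the same rate. If $\rho<1$, or if $\rho=1$ and the parameter is not zero, every confidence set that is valid under arbitrary heterogeneity is unbounded with probability bounded away from zero.
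\end{abstract}

\section{Introduction}

Binary outcomes, such as part-time work or promotion, are often recorded on a network of workers and firms. A natural model for them is a logit version of the model of \citet{AKM}, with a worker effect, a firm effect, and a coefficient $\theta$ on covariates. The difficulty is that each effect is shared by only a few observations.

One way to proceed is to estimate the effects together with $\theta$. The guarantees for this approach require degrees to grow. In the closely related Bradley--Terry model with covariates, for example, \citet{Yan} requires an average degree at least logarithmic in the number of agents.

Another way is to difference the effects out. \citet{Charbonneau}, \citet{Graham} and \citet{Jochmans} do so using groups of four agents, in data where every pair of agents has an outcome. For arbitrary networks, \citet[Proposition 5]{BD} use the functional differencing approach of \citet{Bonhomme} to characterize all the moment restrictions on $\theta$. They exhibit informative restrictions for loops of two and three workers, and leave identification, asymptotic properties and inference open. \citet{DHW} show that $\theta$ is identified from the distribution of the data in a fixed configuration under a rank condition. \citet{Crippa} and \citet{Halkiewicz} use disjoint cycles in related models with continuous outcomes.

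However, small configurations only lead to consistent estimators when there are many of them. In the random networks with bounded average degree that we study, the number of loops of any fixed length is $O_p(1)$. We are not aware of a previous estimator of $\theta$ that is known to be consistent in this regime with fixed effects on both sides, or of a result saying when one exists.

In this paper we find a sharp threshold, $\rho=1$, for a measure $\rho$ of effective mobility. Above it, functional differencing along loops of logarithmic length estimates $\theta$ at the parametric rate, with a normal limit and feasible standard errors. Below it, no method delivers confidence sets that are both robust to heterogeneity and bounded with probability tending to one. The threshold is more demanding than connectedness. With two periods and homogeneous firms, the network has a giant component once the average firm has more than one mover, whereas the logit model needs more than four, and more still if the outcome is rare.

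Several ideas come from other literatures. The weights in $\rho$ are Bhattacharyya coefficients, which also determine the recovery threshold in the planted matching problem \citep{SSZ,DWXY}. Our first-moment count of loops, and the device of penalizing paths with atypical partial sums, have counterparts in \citet{DWXY}. Paths of logarithmic length were used to reach the threshold for community detection by \citet{Massoulie} and \citet{MNS}. The link between separation and non-existence of logit estimators is classical \citep{Ford,AA}; see \citet{Zhang} for separation thresholds on comparison graphs when the number of covariates grows. Our negative result is of the type in \citet{GH} and \citet{Dufour}.

Section \ref{sec_mod} presents the model. Section \ref{sec_loops} gives two results that hold on any network. Section \ref{sec_main} contains the main theorem, and Section \ref{sec_rem} discusses its limits. Proofs are in the Appendix.

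\section{A logit model with two-sided heterogeneity\label{sec_mod}}

In this section we describe the model of outcomes, and then the random networks that we use to study it.

\subsection{Description}

There are $J$ firms. Each worker $i$ is matched with between $2$ and $T$ distinct firms, where $T$ is fixed. Each match $(i,j)$ has one outcome,
\begin{equation}\label{eq_model}
Y_{ij}=\boldsymbol 1\{X_{ij}'\theta+\alpha_i+\psi_j+\varepsilon_{ij}>0\},\qquad \theta\in\R^p .
\end{equation}
Let $X$ collect the network and the covariates, and let $A$ collect the effects $\alpha_i$ and $\psi_j$. Given $(A,X)$, the $\varepsilon_{ij}$ are i.i.d.\ standard logistic. The true parameter is $\theta_0$, and probabilities without a subscript refer to it.

Let $S$ be the vector of the totals of $Y$ by worker and by firm, and let $Q=\sum_{(i,j)}X_{ij}Y_{ij}$. The likelihood is proportional to $\exp(\theta'Q+A'S)$. Hence the distribution of $Y$ given $(S,X)$ is proportional to $\exp(\theta'Q)$ and is free of $A$. We call $\phi(Y,X)$ a \emph{moment function at $\theta$} if $\E_\theta[\phi\,|\,X,A]=0$ for all values of $(X,A)$. By Proposition 5 in \citet{BD}, this holds if and only if $\E_\theta[\phi\,|\,S,X]=0$.

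A confidence set $\mathcal C(Y,X)$, possibly randomized, is \emph{robust} at level $1-\delta\in(0,1)$ if
\[
\Pr\nolimits_\theta(\theta\in\mathcal C\,|\,X=x,A=a)\ge 1-\delta\qquad\text{for all }\theta\in\R^p,\ x\text{ and }a .
\]
Equivalently, $\mathcal C$ has coverage at least $1-\delta$ under every joint distribution of $(A,X)$.

\subsection{Probabilistic framework}

For each $J$, the firm effects are fixed numbers. A worker's record consists of her firms, her covariates in each of them, and $\alpha_i$. The records are the points of a Poisson process; that is, they are i.i.d.\ and their number is Poisson. Their distribution may depend on $J$ and on the firm effects, so worker effects, covariates and mobility can all be related to each other and to $\psi$.

Let $\sigma_{ij}^2=\Var(Y_{ij}\,|\,X,A)$. For firms $j\ne j'$ define a measure on $\R^p$ and its total mass,
\begin{equation}\label{eq_b}
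b_{jj'}(\cdot)=\E\sum_{i\text{ matched with }j\text{ and }j'}\sigma_{ij}\,\sigma_{ij'}\,\boldsymbol 1\{X_{ij'}-X_{ij}\in\cdot\,\},\qquad B_{jj'}=b_{jj'}(\R^p),
\end{equation}
and set $b_{jj}=0$. The $J\times J$ matrix $B$ is symmetric. We denote its largest eigenvalue by $\rho_J$.

\begin{assumption}\label{ass}
There are constants $c,C>0$ such that, for all large $J$:

\noindent (i) $|\psi_j|\le C$ and $\|X_{ij}\|\le C$.

\noindent (ii) For $2\le d\le T$ and any $d$ distinct firms, the expected number of workers matched with all of them is at most $CJ^{1-d}$.

\noindent (iii) $B_{jj'}\ge c/J$ for all $j\ne j'$.

\noindent (iv) $\sum_{j\ne j'}\int (e'h-g_{j'}+g_j)^2\,b_{jj'}(dh)\ge cJ$ for all unit vectors $e\in\R^p$ and all $g\in\R^J$.
\end{assumption}

Part (ii) makes the network sparse: firms have bounded expected size. Part (iii) says that the market is not split into isolated segments. Part (iv) rules out collinearity between the covariates and the fixed effects. Worker effects need not be bounded.

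\section{Functional differencing along loops\label{sec_loops}}

The results in this section hold for any network and do not use Assumption \ref{ass}.

\subsection{Moment restrictions}

A \emph{loop} of length $\ell$ is a sequence $\gamma=(j_0,i_1,j_1,\dots,i_\ell,j_\ell)$ with $j_\ell=j_0$, in which the workers are distinct and $i_l$ is matched with two different firms $j_{l-1}$ and $j_l$. Firms may otherwise repeat. We call $j_0$ the root. The loop is \emph{active} if $Y_{i_lj_{l-1}}=0$ and $Y_{i_lj_l}=1$ for all $l$. Let
\[
h(\gamma)=\sum_{l=1}^\ell\left(X_{i_lj_l}-X_{i_lj_{l-1}}\right),
\]
and let $\bar\gamma$ be the same sequence read backwards, so that $h(\bar\gamma)=-h(\gamma)$.

Switching the $2\ell$ outcomes along $\gamma$ is a bijection from the outcomes where $\gamma$ is active to those where $\bar\gamma$ is active. It leaves $S$ unchanged and lowers $Q$ by $h(\gamma)$. Hence
\[
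\Pr\nolimits_\theta(\gamma\text{ active}\,|\,S,X)\,e^{-\theta'h(\gamma)/2}=\Pr\nolimits_\theta(\bar\gamma\text{ active}\,|\,S,X)\,e^{-\theta'h(\bar\gamma)/2}.
\]
Pairing each loop with its reverse gives the following.

\begin{proposition}\label{prop_mom}
Let $w(\gamma)$ be weights that depend on $X$ only and satisfy $w(\bar\gamma)=w(\gamma)$. Then
\[
\E_\theta\Big[\sum_{\gamma\text{ active}}w(\gamma)\,h(\gamma)\,e^{-\theta'h(\gamma)/2}\,\Big|\,S,X\Big]=0 .
\]
\end{proposition}

Configurations C and F in \citet{BD} are the cases $\ell=2$ and $\ell=3$.

\subsection{Separation}

We say that $Y$ is \emph{separated} if $\theta_0'h(\gamma)>0$ for every active loop $\gamma$ with distinct firms $j_1,\dots,j_\ell$. When $\theta_0=0$, this means that no loop is active.

\begin{proposition}\label{prop_sep}
Take any distribution of $(A,X)$, and suppose that $\Pr(Y\text{ is separated})\ge\kappa$.

\noindent (i) Every robust confidence set of level $1-\delta$ is unbounded with probability at least $(1-\delta)\kappa$. If $\theta_0=0$, it also contains any given $\theta_1\in\R^p$ with probability at least $(1-\delta)\kappa$.

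\noindent (ii) Let $\theta_1=t\theta_0$ with $t>1$, or let $\theta_1$ be arbitrary if $\theta_0=0$. Every square-integrable scalar moment function $\phi$ at $\theta_1$ satisfies $\kappa\,(\E\phi)^2\le(1-\kappa)\Var(\phi)$.

\noindent (iii) With probability at least $\kappa$, the set of maximizers of the conditional likelihood given $(S,X)$ is empty or unbounded.
\end{proposition}

Part (i) applies to all methods, including those based on moment inequalities. Part (ii) bounds the signal-to-noise ratio of every functional differencing restriction, even at values $\theta_1$ close to $\theta_0$.

\section{Model parameters in sparse networks\label{sec_main}}

In this section we define the estimators, state the main result, and work out an example.

\subsection{Estimators}

Fix an integer $k\ge3$, and let $K=\lceil 2\log_2J\rceil$ and $L=kK$. Starting from its root, cut a loop of length $L$ into $K$ \emph{blocks} of $k$ consecutive workers. Let $H_1,\dots,H_K$ be the sums of the covariate differences within blocks, so that $h(\gamma)=H_1+\dots+H_K$. Define
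\begin{equation}\label{eq_Z}
f_\theta(\gamma)=\prod_{l=1}^K\exp\Big(-\frac{\|H_l\|^2}{\sqrt k}-\frac{\theta'H_l}{2}\Big),\qquad Z(\theta)=\sum_{\gamma}f_\theta(\gamma),
\end{equation}
where the sum runs over active loops of length $L$. The function $Z$ is convex, and $\nabla Z(\theta)$ is a moment function at $\theta$ by Proposition \ref{prop_mom}. The quadratic penalty prevents a few atypical paths from dominating its variance. The \emph{loop estimator} and its estimated variance are
\[
\widehat\theta=\underset{\theta\in\R^p}{\operatorname{argmin}}\,Z(\theta),\qquad
\widehat\Omega=[\nabla^2Z(\widehat\theta)]^{-1}\,V(\widehat\theta)\,[\nabla^2Z(\widehat\theta)]^{-1}.
\]
Here $V(\theta)=\sum\nabla f_\theta(\gamma)\nabla f_\theta(\gamma')'$, summed over ordered pairs of active loops of length $L$ that share at least one worker, including $\gamma=\gamma'$.

We also consider the conditional maximum likelihood estimator $\widetilde\theta$, which sets the conditional score $s(\theta)=Q-\E_\theta[Q\,|\,S,X]$ to zero, and the confidence set
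\[
\mathcal C_\delta=\Big\{\theta\in\R^p:\ \|s(\theta)\|^2\le\frac1{4\delta}\sum_{(i,j)}\|X_{ij}\|^2\Big\}.
\]
We have $\E_\theta[\|s(\theta)\|^2\,|\,X,A]\le\tr\Var_\theta(Q\,|\,X,A)\le\frac14\sum\|X_{ij}\|^2$. By Markov's inequality, $\mathcal C_\delta$ is therefore robust at level $1-\delta$, on every network and in every sample.

\subsection{Characterization}

\begin{theorem}\label{thm}
Let Assumption \ref{ass} hold, with $\theta_0$ fixed and $J\to\infty$.

\medskip
\noindent (a) Suppose that $\liminf\rho_J>1$.

(i) There is a $k_0$ such that, for every fixed $k\ge k_0$, $\widehat\theta$ exists and is unique with probability tending to one, and
\[
\widehat\theta-\theta_0=O_p(J^{-1/2}),\qquad \widehat\Omega^{-1/2}(\widehat\theta-\theta_0)\xrightarrow{d}\mathcal N(0,I_p).
\]

(ii) With probability tending to one $\widetilde\theta$ exists, is unique, and belongs to $\mathcal C_\delta$. For every $\delta\in(0,1)$,
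\[
\sup_{\theta\in\mathcal C_\delta}\|\theta-\theta_0\|=O_p(J^{-1/2}).
\]

\noindent (b) Suppose that $\limsup\rho_J<1$, or that $\theta_0\ne0$ and $\rho_J\le1$ for all large $J$. Then there is a $\kappa>0$ such that $\Pr(Y\text{ is separated})\ge\kappa$ for all large $J$. Hence all the conclusions of Proposition \ref{prop_sep} hold, with a constant that does not depend on $J$.
\end{theorem}

There are $O_p(J)$ observations, so the rate in (a) could not be improved even if all the effects were known.

To see where $\rho_J$ comes from, note that a loop is informative only if it could plausibly be active in either direction. Given $(X,A)$, the geometric mean of the probabilities that $\gamma$ and $\bar\gamma$ are active is the product of the $\sigma_{ij}$ along the loop. The expected sum of these products over loops of length $\ell$ is $\tr(B^\ell)$, which behaves like $\rho_J^\ell$. When $\rho_J>1$, long loops are numerous enough to offset their small probabilities. They overlap heavily, however, and most of the proof consists in controlling the overlaps.

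\subsection{Example: two periods}

Consider the case studied by \citet{BD}, with two periods and covariates that are constant within a match. Movers follow model (\ref{eq_model}) with $T=2$. Stayers do not affect the conditional likelihood. They do not help with confidence sets either. Any change in $(\theta,\psi)$ can be absorbed in a stayer's own effect, so their outcomes act as a randomization device, which Proposition \ref{prop_sep}(i) allows for.

Suppose that the firms have equal effects and that each mover draws her two firms uniformly, independently of her other characteristics. If the average firm has $\mu$ movers, then $\rho_J=\mu\,\E[\sigma_{ij}\sigma_{ij'}]\le\mu/4$. The network has a giant component as soon as $\mu>1$, yet part (b) applies whenever $\mu<4$. If all success probabilities are close to $0.1$, the threshold is close to $\mu=11$. For every $\mu$, the expected number of loops of length $\ell$ is at most $C^\ell$, so the data contain only $O_p(1)$ copies of configurations C and F.

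\section{Remarks on estimation\label{sec_rem}}

The expected number of terms in $Z$ is at most $C^L$, which is polynomial in $J$. The exponent grows with $k$, and our choice of $k_0$ grows as $\rho_J$ approaches one, so direct enumeration may be costly. In contrast, $\widetilde\theta$ and $\mathcal C_\delta$ involve no tuning. They require conditional expectations given $S$, which can be approximated by simulation \citep{BPV}.

Three questions remain open. First, Theorem \ref{thm} does not cover sequences with $\rho_J\to1$ unless $\rho_J\le1$ and $\theta_0\ne0$. Second, Proposition \ref{prop_sep}(i) uses large values of $\theta$ when $\theta_0\neq0$. If $\theta$ is known to lie in a compact set, part (ii) still shows that moment equalities fail, but we have not ruled out methods based on inequalities. Third, we obtain the rate of $\widetilde\theta$ but not its limit distribution, and we do not claim that the asymptotic variance of $\widehat\theta$ is minimal.

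\begin{thebibliography}{99}\small
\bibitem[Abowd et al.(1999)]{AKM} Abowd, J., F. Kramarz, and D. Margolis (1999): ``High wage workers and high wage firms,'' \emph{Econometrica}, 67, 251--333.
\bibitem[Albert and Anderson(1984)]{AA} Albert, A., and J. Anderson (1984): ``On the existence of maximum likelihood estimates in logistic regression models,'' \emph{Biometrika}, 71, 1--10.
\bibitem[Bartolucci et al.(2021)]{BPV} Bartolucci, F., C. Pigini, and F. Valentini (2021): ``MCMC conditional maximum likelihood for the two-way fixed-effects logit,'' MPRA Paper 110034.
\bibitem[Bonhomme(2012)]{Bonhomme} Bonhomme, S. (2012): ``Functional differencing,'' \emph{Econometrica}, 80, 1337--1385.
\bibitem[Bonhomme and Dano(2024)]{BD} Bonhomme, S., and K. Dano (2024): ``Functional differencing in networks,'' \emph{Revue \'Economique}, 147--175; arXiv:2307.11484.
\bibitem[Charbonneau(2017)]{Charbonneau} Charbonneau, K. (2017): ``Multiple fixed effects in binary response panel data models,'' \emph{Econometrics Journal}, 20, S1--S13.
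\bibitem[Crippa(2025)]{Crippa} Crippa, F. (2025): ``Complementarities in sparse two-sided interaction models,'' arXiv:2510.22884.
\bibitem[Dano et al.(2025)]{DHW} Dano, K., B. Honor\'e, and M. Weidner (2025): ``Binary choice logit models with general fixed effects for panel and network data,'' arXiv:2508.11556.
\bibitem[Ding et al.(2021)]{DWXY} Ding, J., Y. Wu, J. Xu, and D. Yang (2021): ``The planted matching problem: Sharp threshold and infinite-order phase transition,'' arXiv:2103.09383.
\bibitem[Dufour(1997)]{Dufour} Dufour, J.-M. (1997): ``Some impossibility theorems in econometrics with applications to structural and dynamic models,'' \emph{Econometrica}, 65, 1365--1387.
\bibitem[Ford(1957)]{Ford} Ford, L. (1957): ``Solution of a ranking problem from binary comparisons,'' \emph{American Mathematical Monthly}, 64, 28--33.
\bibitem[Gleser and Hwang(1987)]{GH} Gleser, L., and J. Hwang (1987): ``The nonexistence of $100(1-\alpha)\%$ confidence sets of finite expected diameter in errors-in-variables and related models,'' \emph{Annals of Statistics}, 15, 1351--1362.
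\bibitem[Graham(2017)]{Graham} Graham, B. (2017): ``An econometric model of network formation with degree heterogeneity,'' \emph{Econometrica}, 85, 1033--1063.
\bibitem[Halkiewicz(2026)]{Halkiewicz} Halkiewicz, S. (2026): ``Exact inference in fixed-effect regressions with concentrated identifying variation,'' arXiv:2608.04839.
\bibitem[Jochmans(2018)]{Jochmans} Jochmans, K. (2018): ``Semiparametric analysis of network formation,'' \emph{Journal of Business and Economic Statistics}, 36, 705--713.
\bibitem[Last and Penrose(2017)]{LP} Last, G., and M. Penrose (2017): \emph{Lectures on the Poisson Process}, Cambridge University Press.
\bibitem[Liu and Privault(2023)]{LiuP} Liu, Q., and N. Privault (2023): ``Normal approximation of subgraph counts in the random-connection model,'' arXiv:2301.12145.
\bibitem[Massouli\'e(2014)]{Massoulie} Massouli\'e, L. (2014): ``Community detection thresholds and the weak Ramanujan property,'' \emph{Proceedings of STOC}, 694--703.
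\bibitem[Mossel et al.(2018)]{MNS} Mossel, E., J. Neeman, and A. Sly (2018): ``A proof of the block model threshold conjecture,'' \emph{Combinatorica}, 38, 665--708.
\bibitem[Semerjian et al.(2020)]{SSZ} Semerjian, G., G. Sicuro, and L. Zdeborov\'a (2020): ``Recovery thresholds in the sparse planted matching problem,'' \emph{Physical Review E}, 102, 022304.
\bibitem[Yan(2025)]{Yan} Yan, T. (2025): ``Inference in a generalized Bradley-Terry model for paired comparisons with covariates and a growing number of subjects,'' arXiv:2507.22472.
\bibitem[Zhang(2026)]{Zhang} Zhang, Y. (2026): ``Interpolation and separability thresholds of Bradley-Terry regression on comparison graphs,'' arXiv:2612.03258.
\end{thebibliography}

\appendix
\begin{center}{\LARGE APPENDIX}\end{center}

\section{Proofs}

Throughout, we direct a match from the firm to the worker if its outcome is $0$, and from the worker to the firm if it is $1$. Directed cycles are then the active loops with distinct firms, up to the choice of the root.

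\subsection{Proof of Proposition \ref{prop_sep}}

Fix $x$ and a separated $y$. Give the match $(i,j)$ the length $(2y_{ij}-1)x_{ij}'\theta_0$. Every directed cycle has positive length, and this remains true after subtracting a small $\epsilon>0$ from each length. Let $d(\cdot)$ be the shortest length, so modified, of a possibly empty directed path ending at a given vertex. Along each match, $d(\text{head})\le d(\text{tail})+\text{length}-\epsilon$. Setting $g_i=d(i)$ for workers and $g_j=-d(j)$ for firms, we obtain
\begin{equation}\label{eq_pot}
(2y_{ij}-1)(x_{ij}'\theta_0+g_i+g_j)\ge\epsilon\qquad\text{for all matches}.
\end{equation}
Thus $y$ is the unique maximizer of $\theta_0'Q+g'S$ over all outcomes. In particular, it is the unique maximizer of $\theta_0'Q$ among outcomes with the same $S$. If $\theta_0=0$, it is the only outcome with this value of $S$.

\emph{Part (i).} Under $\theta=\theta_1+t\theta_0$ and $a=tg$, the probability $P_t$ of $Y=y$ tends to one as $t\to\infty$, by (\ref{eq_pot}). Robustness gives
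\[
\Pr(\theta_1+t\theta_0\in\mathcal C\,|\,Y=y,X=x)\ge1-\delta/P_t\to1-\delta .
\]
The left-hand side involves only the randomization in $\mathcal C$. If $\theta_0=0$, every $\theta_1$ is therefore covered with conditional probability at least $1-\delta$. In all cases there is a divergent sequence of points whose conditional coverage has lower limit at least $1-\delta$. By Fatou's lemma, $\mathcal C$ contains infinitely many of them with conditional probability at least $1-\delta$. Averaging over separated $(y,x)$ gives the claim.

\emph{Part (ii).} Let $\bar\kappa=\Pr(Y\text{ is separated}\,|\,S,X)$, and let $\mathcal L$ be the ratio of the conditional likelihoods at $\theta_1$ and $\theta_0$. If $\bar\kappa>0$, exactly one outcome with the given $S$ is separated. It has conditional probability $\bar\kappa$ and it maximizes $\mathcal L$. Hence $\mathcal L\le1/\bar\kappa$ and $\E[\mathcal L^2\,|\,S,X]\le1/\bar\kappa$. For any real $z$ we have $\E[(1-z\phi)\mathcal L\,|\,S,X]=1$, so $\E[(1-z\phi)^2\,|\,S,X]\ge\bar\kappa$ by Cauchy--Schwarz. Taking expectations and minimizing over $z$ gives $(\E\phi)^2\le(1-\kappa)\E\phi^2$, which is the claim.

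\emph{Part (iii).} At a separated outcome, the conditional likelihood is non-decreasing in the direction $\theta_0$. It is constant if $\theta_0=0$. \qed

\subsection{Preliminaries}

From now on Assumption \ref{ass} holds and $J$ is large. Positive constants $c,C$ may change from line to line and never depend on $J$.

The workers' records, with their outcomes added, form a Poisson process. We use two facts about it \citep[Theorems 4.4 and 20.4]{LP}. By the \emph{Mecke formula}, the expected sum of a function over $n$-tuples of distinct points is its integral against the $n$-fold product of the intensity. By the \emph{Harris inequality}, events that are preserved when points are removed are positively correlated.

A \emph{step} from $j$ to $j'$ is a worker with $Y_{ij}=0$ and $Y_{ij'}=1$. Its increment is $h=X_{ij'}-X_{ij}$. In the logit model this pair of outcomes has probability $\sigma_{ij}\sigma_{ij'}e^{(\theta_0'h+\psi_{j'}-\psi_j)/2}$. Steps from $j$ to $j'$ thus have intensity
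\begin{equation}\label{eq_step}
e^{(\theta_0'h+\psi_{j'}-\psi_j)/2}\,b_{jj'}(dh),
\end{equation}
with total mass at most $C/J$. The firm effects telescope along a sequence of steps. Also, $b_{j'j}$ is the image of $b_{jj'}$ under $h\mapsto-h$.

Let $b^{(n)}_{jj'}$ be the sum of the convolutions $b_{jj_1}*b_{j_1j_2}*\dots*b_{j_{n-1}j'}$ over the intermediate firms. Its mass is $(B^n)_{jj'}$.

\begin{lemma}\label{lem_var}
For all firms $j_0,j_3$ and unit vectors $e$, the variance of $e'H$ under the probability measure proportional to $b^{(3)}_{j_0j_3}(dH)$ is at least $c$.
\end{lemma}

\begin{proof}
Let $\mu_{jj'}$ and $v_{jj'}$ be the mean and variance of $e'h$ under $b_{jj'}/B_{jj'}$, with $\mu_{jj}=v_{jj}=0$. They are bounded, and $\mu$ is antisymmetric. Let $\bar\mu$ be the mean of $e'H$. Apart from $O(J)$ excluded pairs, each pair $(j,j')$ of intermediate firms has probability at least $c/J^2$. So the variance is at least
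\[
\frac c{J^2}\sum_{j,j'}\big[v_{jj'}+(\mu_{j_0j}+\mu_{jj'}+\mu_{j'j_3}-\bar\mu)^2\big]-\frac CJ .
\]
Replacing the matrix inside the square by its antisymmetric part does not increase the sum of squares. That part is $\mu_{jj'}+g_j-g_{j'}$, with $g_j=(\mu_{j_0j}-\mu_{jj_3})/2$. By Assumption \ref{ass}(iv) and $B_{jj'}\le C/J$, the resulting sum is at least $cJ^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}(b)}

Consider a cyclic sequence $\mathbf j$ of $\ell\ge2$ distinct firms, up to rotation. Let $n_{\mathbf j}$ be the expected number of directed cycles that visit these firms in this order and have $\theta_0'h\le0$. By the Mecke formula and (\ref{eq_step}), $n_{\mathbf j}$ is the integral of $\boldsymbol 1\{\theta_0'h\le0\}e^{\theta_0'h/2}$ against the convolution of the measures $b$ along $\mathbf j$. In particular, $n_{\mathbf j}\le(C/J)^\ell\le1/2$. The absence of such cycles is preserved when workers are removed. The Harris inequality then gives
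\[
\Pr(Y\text{ is separated})\ge\prod_{\mathbf j}(1-n_{\mathbf j})\ge\exp\Big(-2\sum_{\mathbf j}n_{\mathbf j}\Big).
\]
Dropping the requirement that firms be distinct,
\[
\sum_{\mathbf j}n_{\mathbf j}\le\sum_{\ell\ge2}\frac{\tr(B^\ell)}{\ell}\,\eta_\ell,
\]
where $\eta_\ell\le1$ is the mean of $e^{-|\theta_0'h|/2}$ under the probability measure proportional to $\sum_jb^{(\ell)}_{jj}$. Since $B$ is symmetric and non-negative, $\tr(B^\ell)\le\rho_J^{\ell-2}\sum_{j,j'}B_{jj'}^2\le C\rho_J^{\ell-2}$. The series is therefore bounded if $\limsup\rho_J<1$.

Suppose now that $\theta_0\ne0$ and $\rho_J\le1$. Conditionally on every third firm of the closed walk, $\theta_0'h$ is a sum of $\lfloor\ell/3\rfloor$ independent bounded terms and an independent remainder. By Lemma \ref{lem_var}, each of these terms has variance at least $c$. By the Berry--Esseen theorem, any interval of length one has probability at most $C/\sqrt\ell$. Hence $\eta_\ell\le C/\sqrt\ell$, and the series is at most $C\sum\ell^{-3/2}$. \qed

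\subsection{Blocks}

In the rest of the Appendix, $\liminf\rho_J>1$ and $f=f_{\theta_0}$. We call the $l$-th factor in (\ref{eq_Z}), at $\theta_0$, the weight of block $l$. It is at most
\[
M=\exp\big(\sqrt k\,\|\theta_0\|^2/16\big)\ge1 .
\]
Define
\[
G_{jj'}=\int e^{-\|H\|^2/\sqrt k}\,b^{(k)}_{jj'}(dH),\qquad \dot G_{jj'}=\int H\,e^{-\|H\|^2/\sqrt k}\,b^{(k)}_{jj'}(dH),
\]
and let $N_n=\sum_{l=0}^{n-1}G^l\dot G\,G^{n-1-l}$, taken one coordinate of $H$ at a time. The matrix $G$ is symmetric and $\dot G$ is antisymmetric. Let $\lambda$ be the largest eigenvalue of $G$.

By (\ref{eq_step}), integrating the weights of $n$ consecutive blocks from $j$ to $j'$ gives $e^{(\psi_{j'}-\psi_j)/2}(G^n)_{jj'}$. If we also multiply by the sum of their increments, we get $e^{(\psi_{j'}-\psi_j)/2}(N_n)_{jj'}$.

\begin{lemma}\label{lem_G}
There is a $k_0\ge3$ such that, for every fixed $k\ge k_0$, we have $\lambda\ge2M$, $\tr(G^K)=(1+o(1))\lambda^K$, and
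\[
(G^n)_{jj'}\le C\lambda^n/J\quad(n\ge1),\qquad |(N_n)_{jj'}|\le C\lambda^n/J\quad(n\ge2).
\]
The constant $C$ depends on $k$ but not on $n$.
\end{lemma}

\begin{proof}
Consider a symmetric non-negative matrix $F$ with entries at most $C/J$ and off-diagonal entries at least $c/J$. Both $B$ and $G$ are of this type. The largest eigenvalue $\lambda_F$ lies between two positive constants. The associated unit eigenvector $\xi$ has entries at most $C/\sqrt J$, by Cauchy--Schwarz in the eigenvalue equation. Hence $\sum_j\xi_j\ge c\sqrt J$, and the same equation gives $\xi_j\ge c/\sqrt J$. The Markov matrix $F_{jj'}\xi_{j'}/(\lambda_F\xi_j)$ thus has off-diagonal entries at least $c/J$, so it contracts total variation by a constant factor $\tau<1$. The other eigenvalues of $F$ are therefore at most $\tau\lambda_F$ in modulus.

Take first $F=B$. Consider the stationary chain that moves from $j$ to $j'$ with increment $h$ according to $b_{jj'}(dh)\xi_{j'}/(\rho_J\xi_j)$. Its stationary distribution is $(\xi_j^2)$. Its increments are bounded, have mean zero by antisymmetry, and have geometrically decaying covariances. The sum $H$ of $k$ increments thus satisfies $\E\|H\|^2\le C'k$, with $C'$ independent of $k$. By Jensen's inequality,
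\[
\lambda\ge\xi'G\xi=\rho_J^k\,\E\,e^{-\|H\|^2/\sqrt k}\ge\rho_J^k\,e^{-C'\sqrt k}.
\]
This exceeds $2M$ for all $k\ge k_0$, for some $k_0$.

Now fix $k$ and take $F=G$. We have $|\tr(G^K)-\lambda^K|\le(\tau\lambda)^{K-2}\sum G_{jj'}^2=o(\lambda^K)$. Next, write $G^l=\lambda^l\xi\xi'+R_l$, with operator norm $\|R_l\|\le(\tau\lambda)^l$. Since $\xi'\dot G\xi=0$,
\[
\|G^l\dot G\,G^{n-1-l}\|\le C\lambda^{n}(\tau^l+\tau^{n-1-l}),
\]
so $\|N_n\|\le C\lambda^n$. Finally, the rows and columns of $G$ and $\dot G$ have Euclidean norm at most $C/\sqrt J$. The entrywise bounds follow from $G^n=G\,G^{n-2}G$ and $N_n=\dot GG^{n-1}+GN_{n-2}G+G^{n-1}\dot G$ for $n\ge2$, with $N_0=0$.
\end{proof}

\subsection{Overlapping loops}

Fix $k\ge k_0$; constants may now depend on $k$. From here on, ``loop'' means an active loop of length $L$.

The \emph{union} of $m$ loops is the graph formed by the workers, firms and matches that they use. Let $\chi$ be its number of edges minus its number of vertices, and let $r$ be $mL$ minus its number of workers. The tuple is \emph{linked} if the graph on $\{1,\dots,m\}$ that joins loops with a common worker is connected.

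\begin{lemma}\label{lem_over}
Fix integers $m\ge1$ and $\nu\ge0$. The expected sum of $f(\gamma_1)\cdots f(\gamma_m)$, over tuples with a connected union and $\chi+2r/L\ge\nu$, is at most $L^CJ^{-\nu}\lambda^{mK}$. Moreover, every linked tuple satisfies $\chi+\lfloor r/L\rfloor\ge m-1$.
\end{lemma}

\begin{proof}
The \emph{shape} of a tuple is the isomorphism class of its union, together with the $m$ rooted loops in it. We count shapes and then bound the contribution of each.

All degrees in the union are at least two, and $\sum(\text{degree}-2)=2\chi$. Mark the $m$ roots and the vertices of degree at least three. There are at most $2\chi+m$ marked vertices. They cut the union into at most $3\chi+m$ \emph{chains}, that is, directed paths with marked ends (possibly equal) and unmarked interior. Each loop is a concatenation of distinct chains. A shape is determined by the types of the marked vertices, the ends and lengths of the chains, and the list of chains in each loop. The union has at most $2mL$ edges, so each of these $O(\chi+1)$ items takes $O(L)$ values. Hence there are at most $L^{C(\chi+1)}$ shapes with a given $\chi$.

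Fix a shape. For each chain, choose one loop that uses it, and \emph{keep} the blocks of that loop that lie inside the chain. These blocks are consecutive and cover all but at most $2k$ workers of the chain. Let $n$ be the total number of kept blocks. They have no worker in common, so $mK-n\ge r/k$. Bound the weight of each of the other $mK-n$ blocks by $M$, and apply the Mecke formula.

By Lemma \ref{lem_G}, a run of $n'\geq1$ kept blocks between two given firms contributes at most $C\lambda^{n'}/J$. Here we drop the requirement that its interior firms be distinct, which only increases the sum. Replace each run by a single worker of degree two. This preserves $\chi$ and leaves at most $C(\chi+1)$ vertices. Apart from the factor $\lambda^n$, each worker of degree $d$ now contributes at most $CJ^{1-d}$, by Assumption \ref{ass}(ii), and summing over each firm contributes $J$. The total exponent of $J$ is the number of vertices minus the number of edges. The shape thus contributes at most
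\[
C^{\chi+1}J^{-\chi}\lambda^nM^{mK-n}\le C^{\chi+1}J^{-\chi}\,2^{-r/k}\lambda^{mK}\le C^{\chi+1}J^{-\chi-2r/L}\lambda^{mK},
\]
where we used $\lambda\ge2M$ and $2^{-K}\le J^{-2}$. Summing over shapes gives at most
\[
\lambda^{mK}\sum_{\chi\ge0}L^{C(\chi+1)}J^{-\max(\chi,\nu)}.
\]
Since $L=O(\log J)$, this proves the first claim.

For the second claim, order a linked tuple so that each loop shares a worker with an earlier one. The first loop has $\chi\ge0$. If a later loop has no new edge, it raises $r$ by $L$. Otherwise, each of its new vertices meets at least two new edges, and some new edge meets an old vertex. It then adds more edges than vertices, and raises $\chi$ by at least one.
\end{proof}

Let $F_s=\sum_\gamma g_s(\gamma)$, for $s=1,\dots,m$, where $g_s(\gamma)$ depends only on $\gamma$ and the records of its workers. Expand $\E[F_1\cdots F_m]$ and group the loops into linked components. By the Mecke formula the expectation factorizes over components. Comparing with the relation between moments and cumulants gives the standard identity (see \citealp{LiuP}, for similar expansions)
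\begin{equation}\label{eq_cum}
\operatorname{cum}(F_1,\dots,F_m)=\E\sum_{\text{linked}}g_1(\gamma_1)\cdots g_m(\gamma_m).
\end{equation}
We always have $\|h(\gamma)\|\le CL$. If $|g_s|\le L^Cf$, Lemma \ref{lem_over} therefore gives
\begin{equation}\label{eq_cumbound}
|\operatorname{cum}(F_1,\dots,F_m)|\le L^CJ^{1-m}\lambda^{mK}.
\end{equation}
For the variance of $\nabla Z(\theta_0)$ we need the exact power of $L$.

\begin{lemma}\label{lem_sharp}
$\|\Var(\nabla Z(\theta_0))\|\le CL^2\lambda^{2K}/J$.
\end{lemma}

\begin{proof}
By (\ref{eq_cum}), the variance is $\frac14\E\sum f(\gamma)f(\gamma')h(\gamma)h(\gamma')'$, summed over pairs that share $r\ge1$ workers. Call a pair \emph{simple} if $r<L/2$ and the shared workers are cyclically consecutive in both loops, in the same order, and joined by the same $r-1$ firms.

We first show that a linked pair with $\chi+2r/L<2$ is simple. By Lemma \ref{lem_over}, such a pair has $\chi=1$ and $r<L/2$. Each loop then has an edge outside the other. By the last paragraph of the proof of Lemma \ref{lem_over}, each loop on its own has $\chi=0$, so it is a directed cycle. The edges of $\gamma'$ outside $\gamma$ form paths that meet $\gamma$ only at their ends, and each path adds one to $\chi$. So there is only one such path. The rest of $\gamma'$ is a directed path in $\gamma$, possibly a single vertex, and the pair is simple. By Lemma \ref{lem_over}, non-simple pairs thus contribute at most $L^C\lambda^{2K}/J^2$, which is negligible.

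For simple pairs, fix $r$ and the positions $l,l'$ of the first shared worker in the two loops. Let $\pi$ and $\pi'$ be the sequences of $r$ steps that the shared workers form in $\gamma$ and $\gamma'$. They can differ only in their first and last firms, so there are at most $T^2$ choices of $\pi'$ given $\pi$. Let $I_l(\pi)$ be the integral of $f(\gamma)h(\gamma)$ over the other $L-r$ steps of $\gamma$. By the Mecke formula, these pairs contribute the integral of $\frac14\sum_{\pi'}I_l(\pi)I_{l'}(\pi')'$ over $\pi$.

Let $f_l(\pi)$ be the product of the weights of the blocks contained in $\pi$. At most two other blocks meet $\pi$. The remaining $n$ blocks are cyclically consecutive, and $2\le n\le K-r/k$. The blocks that meet $\pi$ contribute a vector of norm at most $Cr$ to $h(\gamma)$. Integrate first over the $n$ remaining blocks. By the bounds on $G^n$ and $N_n$ in Lemma \ref{lem_G}, the result has norm at most $Cr\lambda^n/J$, times the weights of the blocks that meet $\pi$. Next, bound the weights of the partly covered blocks by $M$, and integrate over their at most $2k$ free steps. Each of these integrations contributes at most $C$, by (\ref{eq_step}). Hence
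\[
\|I_l(\pi)\|\le Cr\,f_l(\pi)\,\lambda^{K-r/k}/J .
\]
We have $f_{l'}(\pi')\le M^{r/k}$. By Lemma \ref{lem_G} and (\ref{eq_step}), the integral of $f_l(\pi)$ over $\pi$ is at most $CJ\lambda^{r/k}$. Simple pairs thus contribute at most
\[
\sum_{l,l'=1}^L\ \sum_{r\ge1}Cr^2\,\frac{\lambda^{2K}}{J}\Big(\frac M\lambda\Big)^{r/k}\le CL^2\,\frac{\lambda^{2K}}J. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm}(a)(i)}

For $u\in\R^p$, define
\[
U(u)=\frac{\sqrt J\,\nabla Z(\theta_0+u/\sqrt J)}{K\lambda^K},\qquad U=U(0),\qquad\Sigma=\Var(U),\qquad D=\frac{\E\nabla^2Z(\theta_0)}{K\lambda^K}.
\]
By Proposition \ref{prop_mom}, $\E U=0$. By Lemma \ref{lem_sharp}, $\|\Sigma\|\le C$.

\paragraph{Bounds on $D$ and $\Sigma$.} By the Mecke formula, $\E\nabla^2Z(\theta_0)$ equals $\frac14\tr(G^K)$ times the mean of $hh'$ under a probability measure on closed walks. Under this measure, and given the firms at the ends of the blocks, $H_1,\dots,H_K$ are independent with distributions proportional to $e^{-\|H\|^2/\sqrt k}\,b^{(k)}_{jj'}(dH)$. Under the normalized $b^{(k)}_{jj'}$, every unit combination of $H$ has variance at least $c$; this follows from Lemma \ref{lem_var} by conditioning on the firm reached after three steps. The factor $e^{-\|H\|^2/\sqrt k}$ lies between two positive constants, so it changes variances by at most a constant factor. Hence the eigenvalues of $D$ are at least some $c_D>0$.

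Let $W_0=(Q-\E[Q\,|\,X,A])/\sqrt J$, so that $\E\|W_0\|^2\le C$. Differentiating the identity $\E_\theta[\nabla Z(\theta)\,|\,X,A]=0$ at $\theta_0$ gives $D=-\E[UW_0']$. By Cauchy--Schwarz, $\|D\|\le C$, and $c_D^2\le(e'De)^2\le C\,e'\Sigma e$ for unit vectors $e$. So the eigenvalues of $D$ and $\Sigma$ lie between two positive constants.

\paragraph{Normal limit.} By (\ref{eq_cumbound}), the cumulants of $U$ of order $m\ge3$ are $O(L^CJ^{1-m/2})$, so they tend to zero. Hence $\Sigma^{-1/2}U\to\mathcal N(0,I_p)$ in distribution, with convergence of all moments. In particular, there is a $C_0$ such that
\begin{equation}\label{eq_q}
\limsup_{J\to\infty}\,(\E\|U\|^q)^{1/q}\le C_0\sqrt q\qquad\text{for every even }q\ge2 .
\end{equation}

\paragraph{Linearization.} By (\ref{eq_cumbound}) and $\E Z(\theta_0)=\tr(G^K)$, both $Z(\theta_0)/\lambda^K-1$ and $\nabla^2Z(\theta_0)/(K\lambda^K)-D$ tend to zero in $q$-th mean, for every $q$. Fix $R$. For $\|u\|\le R$, expanding $e^{-u'h/(2\sqrt J)}$ shows that $U(u)$ differs from $U+\nabla^2Z(\theta_0)u/(K\lambda^K)$ by at most $CR^2L^3J^{-1/2}Z(\theta_0)/\lambda^K$. Therefore
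\begin{equation}\label{eq_lin}
\sup_{\|u\|\le R}\|U(u)-U-Du\|\to0\qquad\text{in $q$-th mean, for every }q .
\end{equation}
With probability tending to one, $\nabla^2Z(\theta_0)$ is positive definite. The $h(\gamma)$ then span $\R^p$, so $Z$ is strictly convex. By (\ref{eq_lin}), $u'U(u)>0$ on the sphere $\|u\|=R$ with probability arbitrarily close to one, if $R$ and $J$ are large. So $\widehat\theta$ exists and is unique with probability tending to one, and
\[
\sqrt J(\widehat\theta-\theta_0)=-D^{-1}U+o_p(1).
\]

\paragraph{Variance estimation.} By (\ref{eq_cum}), $\E V(\theta_0)=\Var(\nabla Z(\theta_0))$. By the Mecke formula, the variance of an entry of $V(\theta_0)$ involves only those pairs of linked pairs that share a worker. These are linked quadruples, so Lemma \ref{lem_over} bounds this variance by $L^C\lambda^{4K}/J^3$. Hence $JV(\theta_0)/(K\lambda^K)^2=\Sigma+o_p(1)$.

Replacing $\theta_0$ by $\widehat\theta$ multiplies each term of $V$ and $\nabla^2Z$ by $1+O_p(L/\sqrt J)$, uniformly over terms. The sums of the absolute values of these terms are $O_p(L^C\lambda^{2K}/J)$ and $O_p(L^2\lambda^K)$, respectively. The replacement is therefore negligible, and $J\widehat\Omega=D^{-1}\Sigma D^{-1}+o_p(1)$. \qed

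\subsection{Proof of Theorem \ref{thm}(a)(ii)}

We use the loop moments, for one fixed $k\ge k_0$, to bound the slope of the conditional likelihood. Let
\[
W=\frac{s(\theta_0)}{\sqrt J},\qquad \Gamma(u)=\log\E[e^{u'W}\,|\,S,X].
\]
The function $\Gamma$ is convex and non-negative, and $\E\|W\|^2\le\E\|W_0\|^2\le C$. The conditional distribution of $Y$ at $\theta_0+u/\sqrt J$ has density $\mathcal L_u=e^{u'W-\Gamma(u)}$ with respect to the one at $\theta_0$. Consequently,
\begin{equation}\label{eq_score}
s(\theta_0+u/\sqrt J)=\sqrt J\,\big(W-\nabla\Gamma(u)\big).
\end{equation}

Fix an even $q\ge2$. Let $q^*=q/(q-1)\le2$, $R=4\exp(1)\,C_0\sqrt q/c_D$, and $\Delta=\sup_{\|u\|\le R}\|U(u)-Du\|$. By (\ref{eq_q}) and (\ref{eq_lin}), $\E\Delta^q\le(2C_0\sqrt q)^q$ for large $J$. By Markov's inequality, the event
\[
\mathcal E=\big\{\E[\Delta^q\,|\,S,X]\le(4C_0\sqrt q)^q\big\}
\]
has probability at least $1-2^{-q}$.

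Proposition \ref{prop_mom} gives $\E[U(u)\mathcal L_u\,|\,S,X]=0$ for all $u$. On $\mathcal E$, and for all $\|u\|=R$, H\"older's inequality then yields
\[
c_DR\le\|Du\|\le\E[\Delta\mathcal L_u\,|\,S,X]\le4C_0\sqrt q\,\exp\big(\Gamma(q^*u)/q^*-\Gamma(u)\big).
\]
By the choice of $R$, the exponent is at least one. Since $\Gamma\ge0$, we get $\Gamma(q^*u)-\Gamma(u)\ge1$. Convexity then gives $u'\nabla\Gamma(q^*u)\ge1/(q^*-1)=q-1$. The radial derivative of $\Gamma$ is non-decreasing along rays from the origin. Hence, on $\mathcal E$,
\begin{equation}\label{eq_rad}
\frac{u'\nabla\Gamma(u)}{\|u\|}\ge\frac{q-1}R\qquad\text{for all }\|u\|\ge2R .
\end{equation}

The right-hand side of (\ref{eq_rad}) tends to infinity with $q$, while $\|W\|$ and $J^{-1}\sum\|X_{ij}\|^2$ are $O_p(1)$. Given $\epsilon>0$, (\ref{eq_score}) therefore lets us choose $q$ such that, with probability at least $1-\epsilon$ for all large $J$,
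\[
-\frac{u's(\theta_0+u/\sqrt J)}{\|u\|}>\Big(\frac1{4\delta}\sum_{(i,j)}\|X_{ij}\|^2\Big)^{1/2}\qquad\text{for all }\|u\|\ge2R .
\]
On this event, $\mathcal C_\delta$ lies in the ball of radius $2R/\sqrt J$ around $\theta_0$. Outside that ball the conditional log-likelihood is strictly decreasing along rays from $\theta_0$, so it has a maximizer $\widetilde\theta$. The last display also shows that no combination $e'Q$ with $e\neq0$ is constant given $(S,X)$. The conditional log-likelihood is thus strictly concave, and $\widetilde\theta$ is unique. Finally, $s(\widetilde\theta)=0$, so $\widetilde\theta\in\mathcal C_\delta$. \qed

\end{document}
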